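\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\bA}{\mathbf A}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\title[Two-site DMRG from arbitrary initial values]{Two-site DMRG for gapped spin chains: absence of spurious fixed points and convergence from arbitrary initial values}
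\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-site density matrix renormalization group (DMRG) method for uniformly gapped quantum spin chains without false vacua. This class contains all uniformly gapped translation invariant chains whose ground state in infinite volume is unique. We show that after grouping a fixed number of sites, and for a polynomially large rank bound, every fixed point of the method is close to the ground state. If updates are accepted only when they lower the energy by a tolerance, the method finds the ground state in polynomial time from every initial value.
\end{abstract}

\maketitle

\section{Introduction}

The density matrix renormalization group (DMRG) of White~\cite{White92,White93} is an alternating minimization method for the lowest eigenpair of a Hermitian operator $H$ on a tensor product space $\cH_1\otimes\dots\otimes\cH_d$. It attempts to minimize the energy $\langle u,Hu\rangle$ among unit tensors with entries
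\begin{equation}\label{eq:TT}
 u(i_1,\dots,i_d)=G_1(i_1)G_2(i_2)\cdots G_d(i_d),
\end{equation}
where the matrices $G_\mu(i_\mu)$ have at most $D$ rows and columns. Such tensors are called matrix product states or tensor trains~\cite{Oseledets11}. In the two-site method, one merges the factors $G_\mu$ and $G_{\mu+1}$, minimizes over the merged factor by solving an eigenvalue problem, and separates the result by a truncated singular value decomposition (SVD). The index $\mu$ then moves back and forth along the chain. We refer to~\cite{Schollwoeck11,HRS12} for details.

DMRG has been the standard method for one-dimensional quantum systems for three decades, and it is commonly started from a random or a product tensor. It is a long-standing problem to prove that it finds the ground state, and to identify the operators for which it does; see~\cite{SCV08,AAI10,LVV15}. Some assumptions are necessary in view of the hardness results in~\cite{Eisert06,SCV08}. If the spectral gap is bounded below independently of the length of the chain, the area law~\cite{Hastings07,AKLV13} shows that accurate approximations~\eqref{eq:TT} exist, and the algorithms of~\cite{LVV15,ALVV17} compute them in polynomial time. These algorithms, however, are quite different from DMRG.

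For alternating minimization itself, less is known. The one-site method converges locally under a nondegeneracy condition on the Hessian~\cite{RU13}. For positive definite linear systems, which are convex problems, enrichment by residuals yields global convergence with growing ranks~\cite{DS14}. Recent work treats the distribution of local minima of the energy on tensor trains~\cite{Zhang26}, loss landscapes of tree tensor networks~\cite{Furman26}, and a priori error bounds for the time-dependent variant of DMRG~\cite{Kim25}. The two-site method poses an additional difficulty: truncation can increase the energy, and fixed points need not be critical points on the tensor train manifold~\cite{Borovik25}. We are not aware of an earlier result that guarantees convergence to the ground state from arbitrary initial values for a general class of interacting chains.

\subsection{DMRG for gapped spin chains}

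Our model problem is to approximate the ground state $\Omega$, that is, the normalized eigenvector for the lowest eigenvalue $\lambda_0$, of
\begin{equation}\label{eq:model}
 H=\sum_{j=1}^{N-1}h_j\quad\text{on }(\C^q)^{\otimes N},\qquad 0\le h_j\le J_0,
\end{equation}
where $h_j$ acts on the sites $j$ and $j+1$, and $J_0\ge1$. We assume that $\lambda_0$ is simple and that all other eigenvalues are at least $\lambda_0+1$. Here $q$ and $J_0$ are fixed, and $N$ is large.

The gap alone does not suffice. For $q=2$, consider the diagonal operator with entries
\begin{equation}\label{eq:falsevac}
 H(s)=s_1+2\sum_{j=1}^{N-1}|s_j-s_{j+1}|,\qquad s\in\{0,1\}^N.
\end{equation}
Its ground state is $(0,\dots,0)$, but every local change of $(1,\dots,1)$ increases the energy. This configuration is a \emph{false vacuum}: it minimizes the energy on long intervals, given its environment, and yet differs from the ground state in the middle of these intervals.

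We show that in the absence of false vacua, DMRG succeeds. This applies in particular if~\eqref{eq:model} is translation invariant up to boundary terms and the infinite chain has only one ground state. We group the sites into blocks of a length $\ell$ that does not depend on $N$, and we accept an update only if it lowers the energy by a tolerance, which is halved whenever the iteration stalls. Then, for a rank bound $D$ polynomial in $N/\delta$ and for \emph{every} initial value, the iterates satisfy
\[
 1-|\langle u,\Omega\rangle|^2\le\langle u,Hu\rangle-\lambda_0\le\delta
 \qquad\text{after}\qquad O\bigl(N^3+N^2\log(1/\delta)\bigr)\text{ sweeps.}
\]
The initial value may be orthogonal to $\Omega$ and may have an energy error of order $N$.

\subsection{Contributions and outline}

We start from an idea that Bachmayr, Eisenmann and Uschmajew~\cite{BEU23}, building on~\cite{BEKU21}, use for parabolic problems on tensor train manifolds. The operator is split into a large part that respects the low-rank structure and a coupling part that can be controlled, and normal components are estimated through an orthogonal decomposition of the identity along the chain. In Section~\ref{sec:abstract} we transfer this to the local problems of DMRG. We obtain a residual estimate and a nuclear norm estimate for the associated parabolic flow, neither of which involves small singular values.

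The new ingredient appears in Section~\ref{sec:convergence}. We take two copies of the chain and exchange their right halves. By the same splitting, this commutes with the energy except near the cut. If the defect at the cut is small, an induction along the chain shows that a tensor at which DMRG stalls is close to $\Omega$ (Theorem~\ref{thm:stationary}). The defect only has to be smaller than a fixed constant, because the spectral gap prevents the errors from accumulating. Section~\ref{sec:groundstates} constructs the exchange operator from known properties of gapped ground states. Section~\ref{sec:application} contains the main results, Theorems~\ref{thm:mainfixed} and~\ref{thm:mainconv}.

For the classical iteration without acceptance test, we prove that all fixed points are close to $\Omega$, but we do not prove that it converges. Grouping of sites is unnecessary for weakly coupled chains and cannot be avoided in general (Remark~\ref{rem:necessity}). The exponent in our rank bound is large, and we make no attempt to optimize it.

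\section{Abstract formulation}\label{sec:abstract}

Let $\cH=\cH_1\otimes\dots\otimes\cH_d$ be a product of $d\ge2$ finite-dimensional complex Hilbert spaces. We write $\cH_{\le\mu}$, $\cH_{>\mu}$, $\cH_I$ and so on for partial products, the empty product being $\C$. Operators on some of the factors are extended to $\cH$ by the identity. For a Hermitian $H$ on $\cH$ with lowest eigenvalue $\lambda_0$, we put
\[
 A=H-\lambda_0,\qquad \cE(x)=\langle x,Ax\rangle,\qquad
 e(\cS)=\min\{\cE(x)\colon x\in\cS,\ \|x\|=1\},
\]
where $\cS\ne\{0\}$ is a subspace. A \emph{minimizer in $\cS$} is a unit vector attaining $e(\cS)$. We denote by $P_\cS$ the orthogonal projection onto $\cS$ and by $A_\cS=P_\cS A|_\cS$ the compression of $A$.

The SVD of $x\in\cH$ \emph{at bond $\mu$} is $x=\sum_j\sigma_j\,a_j\otimes b_j$ with $\sigma_1\ge\sigma_2\ge\dots>0$ and orthonormal left and right singular vectors $a_j\in\cH_{\le\mu}$ and $b_j\in\cH_{>\mu}$. The number of terms is the rank at this bond. We write $\|x\|_*=\sum_j\sigma_j$ for the nuclear norm and $\tau_r(x)=(\sum_{j>r}\sigma_j^2)^{1/2}$ for the distance to the tensors of rank at most $r$; the bond will be clear from the context. Since $\sigma_j\le\|x\|_*/r$ for $j>r$,
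\begin{equation}\label{eq:stechkin}
 \tau_r(x)\le r^{-1/2}\|x\|_*.
\end{equation}

\subsection{The iteration}

The orthogonalized factors in~\eqref{eq:TT} represent subspaces $\cU_\mu\subseteq\cH_{\le\mu}$ and $\cV_\mu\subseteq\cH_{\ge\mu}$ that are nested,
\begin{equation}\label{eq:nested}
 \cU_0=\cV_{d+1}=\C,\qquad \cU_\mu\subseteq\cU_{\mu-1}\otimes\cH_\mu,\qquad \cV_\mu\subseteq\cH_\mu\otimes\cV_{\mu+1}.
\end{equation}
The local problems are posed on the spaces
\begin{equation}\label{eq:Smu}
 \cS_\mu=\cU_{\mu-1}\otimes\cH_\mu\otimes\cH_{\mu+1}\otimes\cV_{\mu+2},\qquad \mu=1,\dots,d-1.
\end{equation}
Fix a rank bound $D\in\N$. A \emph{truncation} of a unit vector $w\in\cS_\mu$ is obtained by keeping the first $D$ terms of an SVD at bond $\mu$ and normalizing. It again belongs to $\cS_\mu$.

\begin{algorithm}\label{alg:dmrg}
Let $u$ be any unit vector whose ranks are at most $D$. Let $\cV_{\mu+1}$ be the span of its right singular vectors at bond $\mu$, and set $\eta=1$. A forward half sweep performs the following steps for $\mu=1,\dots,d-1$.
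\begin{enumerate}[label=(\alph*)]
\item Compute a minimizer $w$ in $\cS_\mu$ and a truncation $\tilde w$ of $w$.
\item If $\cE(\tilde w)<\cE(u)-\eta$, replace $u$ by $\tilde w$.
\item Let $\cU_\mu$ be the span of the left singular vectors of $u$ at bond $\mu$.
\end{enumerate}
A backward half sweep runs through $\mu=d-1,\dots,1$ and in (c) updates $\cV_{\mu+1}$ from the right singular vectors. Forward and backward half sweeps alternate. After each half sweep in which $u$ was never replaced, $\eta$ is halved.
\end{algorithm}

Ties in (a) may be broken arbitrarily. The test (b) involves only an energy difference, so $\lambda_0$ need not be known. By~\eqref{eq:nested}, the current $u$ always lies in the current $\cS_\mu$ and has ranks at most $D$. The \emph{classical method} is obtained by replacing $u$ by $\tilde w$ in every step.

\begin{definition}\label{def:stationary}
A unit vector $u$ is \emph{$\eta$-stationary}, where $\eta\ge0$, if there are subspaces~\eqref{eq:nested} such that for every $\mu=1,\dots,d-1$ we have $u\in\cS_\mu$, and some truncation $\tilde w$ of some minimizer in $\cS_\mu$ satisfies $\cE(\tilde w)\ge\cE(u)-\eta$.
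\end{definition}

If a half sweep of Algorithm~\ref{alg:dmrg}, in either direction, never replaces $u$, then $u$ is $\eta$-stationary. A fixed point of the classical method, that is, a vector reproduced up to a phase by every step of a half sweep, is $0$-stationary.

\subsection{Basic assumptions}

We call a unit vector $x$ \emph{$\gamma$-minimal} on the interval $I=[a,b]$ of sites if there are subspaces $\cU\subseteq\cH_{<a}$ and $\cV\subseteq\cH_{>b}$ such that
\[
 x\in\cS=\cU\otimes\cH_I\otimes\cV\qquad\text{and}\qquad\cE(x)\le e(\cS)+\gamma.
\]
Such a vector is also $\gamma$-minimal on every subinterval. On the doubled space $\cH\otimes\cH$ we consider
\[
 \bA=A\otimes\id+\id\otimes A
\]
and the unitary operator $F_{>\mu}$ that interchanges the two copies of $\cH_{>\mu}$. We work under the following assumptions, which are verified for the model problem in Section~\ref{sec:application}.

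\begin{enumerate}[label=\textbf{A\arabic*},start=0,itemsep=4pt]
\item\label{A0} (Nearest-neighbor structure) We have $\dim\cH_\mu\le n$ and $H=h_1+\dots+h_{d-1}$, where $h_\mu$ acts on $\cH_\mu\otimes\cH_{\mu+1}$ and $0\le h_\mu\le J$ with $J\ge1$.
\item\label{A1} (Spectral gap) The kernel of $A$ is spanned by a unit vector $\Omega$, and all other eigenvalues of $A$ are at least $1$.
\item\label{A2} (Coarse approximability) There is $r_0\in\N$ with $\tau_{r_0}(\Omega)\le\frac12$ at every bond.
\item\label{A3} (Exchange property) There is $\gamma\in(0,\frac1{64}]$ and, for each $\mu=1,\dots,d-1$, a unitary operator $W_\mu$ on the two copies of $\cH_\mu$ such that $T_\mu=W_\mu F_{>\mu}$ satisfies
\[
 \|(\bA T_\mu-T_\mu\bA)(x\otimes y)\|\le\tfrac18
\]
whenever $x$ and $y$ are $\gamma$-minimal on $\{\mu\}$.
\end{enumerate}

Note that $0\le A\le dJ$. We abbreviate
\begin{equation}\label{eq:constants}
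 \kappa=(n^2+1)J,\qquad \alpha=\frac{\gamma}{\gamma+\kappa},\qquad
 \theta_D=4dJ\Bigl(\frac{4nr_0d^2}{D}\Bigr)^{\alpha}.
\end{equation}

\subsection{Two consequences of operator splitting}

At each bond $\mu$ we split
\begin{equation}\label{eq:splitting}
 A=A_1+A_2,\qquad A_1=A_{\mathrm L}\otimes\id_{\cH_{>\mu}}+\id_{\cH_{\le\mu}}\otimes A_{\mathrm R},\qquad A_2=h_\mu.
\end{equation}
This corresponds to Assumption~A4 of~\cite{BEU23}. The norm of $A_1$ grows with $d$, but $A_1$ is tangent to the manifolds of matrices of fixed rank. Expanding $h_\mu$ in the matrix units of $\cH_\mu$ shows that $A_2$ is a sum of at most $n^2$ tensor products of operators, each product having norm at most $J$. In particular, $A$ increases the rank at bond $\mu$ at most by the factor $n^2+2$.

The first lemma concerns the parabolic flow on a product subspace. Related arguments for rank growth and for nuclear norms are found in~\cite{KU16} and~\cite{Kim25}, respectively.

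\begin{lemma}\label{lem:flow}
Assume~\ref{A0}. Let $\cX\subseteq\cH_{\le\mu}$ and $\cY\subseteq\cH_{>\mu}$ be subspaces and let $c\in\mathbb R$ be such that $K=A_{\cX\otimes\cY}-c\ge0$. Then
\[
 \|e^{-tK}x\|_*\le e^{\kappa t}\|x\|_*\qquad\text{for all }x\in\cX\otimes\cY,\ t\ge0.
\]
\end{lemma}

\begin{proof}
Compressing~\eqref{eq:splitting} gives $K=K_1+K_2$ with $K_1=K_{\mathrm L}\otimes\id+\id\otimes K_{\mathrm R}$ and $0\le K_2\le J$. Thus $K_1\ge-J$. With respect to $\|\cdot\|_*$, the operator $e^{-tK_1}=e^{-tK_{\mathrm L}}\otimes e^{-tK_{\mathrm R}}$ has norm at most
$\|e^{-tK_{\mathrm L}}\|\,\|e^{-tK_{\mathrm R}}\|=\|e^{-tK_1}\|\le e^{Jt}$, and $K_2$ has norm at most $n^2J$. The claim follows from $e^{-tK}=\lim_{m\to\infty}(e^{-tK_1/m}e^{-tK_2/m})^m$.
\end{proof}

The second lemma bounds the residual by the local energy gains. It uses the decomposition of the identity from the proof of the tensor train curvature estimate in~\cite{BEU23}. That the two-site spaces capture the whole residual of a nearest-neighbor operator is well known; see~\cite{HHS18}. Given subspaces~\eqref{eq:nested}, let
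\[
 \cL_\mu=\cU_{\mu-1}\otimes\cH_{\ge\mu},\qquad \cR_\mu=\cH_{\le\mu+1}\otimes\cV_{\mu+2},
\]
so that $\cS_\mu=\cL_\mu\cap\cR_\mu$ and $\cL_1=\cR_{d-1}=\cH$.

\begin{lemma}\label{lem:residual}
Assume~\ref{A0}. Let the unit vector $u$ belong to $\cS_1,\dots,\cS_{d-1}$, and put $\xi=(A-\cE(u))u$ and $g_\nu=\cE(u)-e(\cS_\nu)$. Then
\[
 \|P_{\cR_\mu}\xi\|^2\le dJ\,(g_1+\dots+g_\mu),\qquad \mu=1,\dots,d-1.
\]
\end{lemma}

\begin{proof}
The operator $G=A_{\cS_\nu}-e(\cS_\nu)$ satisfies $0\le G\le dJ$ and $\langle u,Gu\rangle=g_\nu$. Hence
\begin{equation}\label{eq:localres}
 \|P_{\cS_\nu}\xi\|^2=\|(G-g_\nu)u\|^2=\|Gu\|^2-g_\nu^2\le dJg_\nu.
\end{equation}
Write $P_\nu=P_{\cL_\nu}$ and $Q_\nu=P_{\cR_\nu}$, and let $\nu<\mu$. The projections $P_{\nu+1}$ and $Q_\nu$ act on the sites $\le\nu$ and $\ge\nu+2$, respectively, and both fix $u$. Every $h_j$ commutes with at least one of them, so $(\id-P_{\nu+1})(\id-Q_\nu)\xi=0$. Since $\cL_{\nu+1}\subseteq\cL_\nu$, this yields
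\[
 (P_\nu-P_{\nu+1})\xi=(\id-P_{\nu+1})P_\nu Q_\nu\xi=(\id-P_{\nu+1})P_{\cS_\nu}\xi.
\]
Now $\id=\sum_{\nu<\mu}(P_\nu-P_{\nu+1})+P_\mu$ is a sum of mutually orthogonal projections that commute with $Q_\mu$. Therefore $\|Q_\mu\xi\|^2\le\sum_{\nu\le\mu}\|P_{\cS_\nu}\xi\|^2$, and~\eqref{eq:localres} completes the proof.
\end{proof}

\section{Convergence of the iteration}\label{sec:convergence}

Throughout this section we assume~\ref{A0}--\ref{A3}. The local problems need not have a spectral gap, and their energies $e(\cS_\mu)$ may be of order $d$. We will instead control $e(\cL_\mu)$, the part of the energy that is forced by the left subspace alone.

\subsection{Exchange of half chains}

Fix $\mu\le d-1$ and nonzero subspaces $\cU\subseteq\cH_{<\mu}$ and $\cV\subseteq\cH_{>\mu}$. Put
\begin{equation}\label{eq:LRS}
 \cL=\cU\otimes\cH_{\ge\mu},\qquad \cR=\cH_{\le\mu}\otimes\cV,\qquad \cS=\cU\otimes\cH_\mu\otimes\cV.
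\end{equation}

\begin{lemma}\label{lem:exchange}
For the spaces~\eqref{eq:LRS}, the following statements hold.
\begin{enumerate}[label={\upshape(\roman*)},itemsep=3pt]
\item We have $e(\cS)\le e(\cL)+e(\cR)+\frac18$.
\item If $e(\cL)\le\frac14$, there is a subspace $\cU'\subseteq\cU$ of codimension at most $r_0$ such that $\cE(x)>e(\cS)+\gamma$ for all unit vectors $x\in\cU'\otimes\cH_\mu\otimes\cV$.
\item Suppose that a unit vector $u\in\cS$ satisfies
\[
 \cE(u)\le e(\cS)+\gamma,\qquad \cE(u)\le e(\cR)+\tfrac12,\qquad \|P_\cR(A-\cE(u))u\|\le\tfrac18.
\]
Then $e(\cL)\le\frac14$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $T=T_\mu$ acts trivially on the sites $<\mu$ and interchanges the copies of the sites $>\mu$. For arbitrary subspaces it therefore maps
\[
 (\cU^1\otimes\cH_\mu\otimes\cV^1)\otimes(\cU^2\otimes\cH_\mu\otimes\cV^2)
 \quad\text{onto}\quad
 (\cU^1\otimes\cH_\mu\otimes\cV^2)\otimes(\cU^2\otimes\cH_\mu\otimes\cV^1).
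\]
If $x$ and $y$ are $\gamma$-minimal on $\{\mu\}$, then by~\ref{A3} the unit vector $\Psi=T(x\otimes y)$ satisfies
\begin{equation}\label{eq:energyexchange}
 \langle\Psi,(A\otimes\id)\Psi\rangle+\langle\Psi,(\id\otimes A)\Psi\rangle\le\cE(x)+\cE(y)+\tfrac18.
\end{equation}
Minimizers in $\cL$, in $\cR$ and in $\cH$ are $0$-minimal on $\{\mu\}$.

Ad (i). Let $x$ and $y$ be minimizers in $\cL$ and $\cR$. Then $\Psi\in\cS\otimes\cH$, so the left side of~\eqref{eq:energyexchange} is at least $e(\cS)$.

Ad (ii). By~\ref{A2} there is an orthogonal projection $\Pi$ on $\cH_{<\mu}$ of rank at most $r_0$ with $\|(\id-\Pi)\Omega\|\le\frac12$; for $\mu=1$ take $\Pi=\id$. Let $\cU'=\cU\cap\ker\Pi$, and suppose that a unit vector $x\in\cU'\otimes\cH_\mu\otimes\cV$ has $\cE(x)\le e(\cS)+\gamma$. Then $x$ is $\gamma$-minimal on $\{\mu\}$. With a minimizer $y$ in $\cL$ we have $\Psi\in\cL\otimes\cS$. The second term in~\eqref{eq:energyexchange} is thus at least $e(\cS)$, and so
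\[
 \langle\Psi,(A\otimes\id)\Psi\rangle\le\gamma+\tfrac14+\tfrac18\le\tfrac12.
\]
Let $P_\Omega$ be the orthogonal projection onto $\C\Omega$. Since $A\ge\id-P_\Omega$, we get $\|(P_\Omega\otimes\id)\Psi\|^2\ge\frac12$. On the other hand, $\Pi\otimes\id$ commutes with $T$ and hence annihilates $\Psi$. This gives $\|(P_\Omega\otimes\id)\Psi\|\le\|P_\Omega(\id-\Pi)\|\le\frac12$, a contradiction.

Ad (iii). Let $\Psi=T(u\otimes\Omega)\in\cL\otimes\cR$, $\xi=(A-\cE(u))u$ and $B=A_\cR-\cE(u)$. We have $(\id\otimes P_\cR)T=T(P_\cR\otimes\id)$ and $(\bA-\cE(u))(u\otimes\Omega)=\xi\otimes\Omega$. Consequently, in $\cH\otimes\cR$,
\begin{align*}
 (A\otimes\id+\id\otimes B)\Psi&=(\id\otimes P_\cR)(\bA-\cE(u))T(u\otimes\Omega)\\
 &=(\id\otimes P_\cR)(\bA T-T\bA)(u\otimes\Omega)+T(P_\cR\xi\otimes\Omega),
\end{align*}
and this vector has norm at most $\frac14$. The eigenvalues $a$ of $A$ lie in $\{0\}\cup[1,\infty)$, and the eigenvalues $b$ of $B$ are at least $-\frac12$. If $a\ge1$, then $a+b\ge a/2$. Hence $a\le4(a+b)^2$ in all cases. Expanding $\Psi$ in a joint eigenbasis, we obtain
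\[
 e(\cL)\le\langle\Psi,(A\otimes\id)\Psi\rangle\le4\|(A\otimes\id+\id\otimes B)\Psi\|^2\le\tfrac14.\qedhere
\]
\end{proof}

\subsection{Singular values of local minimizers}

Part (ii) of the lemma replaces the missing gap of the local problem by coercivity outside a left subspace of bounded dimension. This suffices to control the truncation, whatever the right subspace is.

\begin{proposition}\label{prop:truncation}
Let subspaces~\eqref{eq:nested} be given with $e(\cL_\mu)\le\frac14$. Then every truncation $\tilde w$ of every minimizer $w$ in $\cS_\mu$ satisfies $\cE(\tilde w)\le e(\cS_\mu)+\theta_D$.
\end{proposition}

\begin{proof}
All ranks and nuclear norms refer to bond $\mu$. Let $\cY=\cH_{\mu+1}\otimes\cV_{\mu+2}$. Apply Lemma~\ref{lem:exchange}(ii) with $\cU=\cU_{\mu-1}$ and $\cV=\cY$, and put $\cX=\cU'\otimes\cH_\mu$. Then
\[
 K=A_{\cX\otimes\cY}-e(\cS_\mu)\ge\gamma.
\]
Write $w=w_0+w_1$ with $w_1=P_{\cX\otimes\cY}w$. The rank of $w_0$ is at most $nr_0$. Projecting the eigenvalue equation $A_{\cS_\mu}w=e(\cS_\mu)w$ onto $\cX\otimes\cY$ gives
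\[
 Kw_1=f,\qquad f=-P_{\cX\otimes\cY}Aw_0.
\]
Here $\|f\|\le dJ$, and $f$ has rank at most $(n^2+2)nr_0$. Since $\sqrt{n^2+2}\le n^2+1$, it follows that $\|f\|_*\le\kappa d\sqrt{nr_0}$. For every $t\ge0$ we have
\[
 w=e^{-tK}w_1+z,\qquad z=w_0+\int_0^te^{-sK}f\,ds,
\]
where $\|e^{-tK}w_1\|\le e^{-\gamma t}$. By Lemma~\ref{lem:flow},
\[
 \|z\|_*\le\sqrt{nr_0}+d\sqrt{nr_0}\,e^{\kappa t}\le2d\sqrt{nr_0}\,e^{\kappa t}.
\]
With $\beta=2d\sqrt{nr_0/D}$, inequality~\eqref{eq:stechkin} thus yields $\tau_D(w)\le e^{-\gamma t}+\beta e^{\kappa t}$. If $\beta\le1$, we choose $t$ with $e^{-(\gamma+\kappa)t}=\beta$ and obtain $\tau_D(w)\le2\beta^\alpha$. For $\beta>1$ this bound is trivial.

The component of $\tilde w\in\cS_\mu$ orthogonal to $w$ has norm $\tau_D(w)$. Since $A_{\cS_\mu}-e(\cS_\mu)$ annihilates $w$ and has norm at most $dJ$, we conclude that $\cE(\tilde w)-e(\cS_\mu)\le dJ\tau_D(w)^2\le\theta_D$.
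\end{proof}

\subsection{Stationary points and number of sweeps}

We can now prove the central estimate.

\begin{theorem}\label{thm:stationary}
Let Assumptions~\ref{A0}--\ref{A3} hold and let $d^2J(\eta+\theta_D)\le\gamma$. Then every $\eta$-stationary vector $u$ satisfies
\[
 \cE(u)\le2d^2J(\eta+\theta_D).
\]
\end{theorem}

\begin{proof}
Take the subspaces from Definition~\ref{def:stationary}, and let $g=\eta+\theta_D$ and $\xi=(A-\cE(u))u$. Note that $g\le\gamma\le\frac1{64}$. We show by induction that $e(\cL_\mu)\le\frac14$ for $\mu=1,\dots,d-1$. For $\mu=1$ this holds since $\cL_1=\cH$.

Suppose that $e(\cL_\nu)\le\frac14$ for all $\nu\le\mu$. Stationarity and Proposition~\ref{prop:truncation} give
\begin{equation}\label{eq:ind1}
 \cE(u)\le e(\cS_\nu)+g\qquad\text{for }\nu\le\mu.
\end{equation}
By Lemma~\ref{lem:residual}, this implies
\begin{equation}\label{eq:ind2}
 \|P_{\cR_\mu}\xi\|^2\le d^2Jg\le\tfrac1{64}.
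\end{equation}
Next we apply Lemma~\ref{lem:exchange}(i) at site $\mu$, with $\cU=\cU_{\mu-1}$ and $\cV=\cH_{\mu+1}\otimes\cV_{\mu+2}$. Together with~\eqref{eq:ind1}, it gives
\begin{equation}\label{eq:ind3}
 \cE(u)\le e(\cL_\mu)+e(\cR_\mu)+\tfrac18+g\le e(\cR_\mu)+\tfrac12.
\end{equation}
If $\mu\le d-2$, we pass to site $\mu+1$, with $\cU=\cU_\mu$ and $\cV=\cV_{\mu+2}$. The spaces~\eqref{eq:LRS} are then $\cL=\cL_{\mu+1}$, $\cR=\cR_\mu$ and $\cS=\cL_{\mu+1}\cap\cR_\mu$. Since $u\in\cS\subseteq\cS_\mu$, the estimates~\eqref{eq:ind1}--\eqref{eq:ind3} provide the three hypotheses of Lemma~\ref{lem:exchange}(iii). Hence $e(\cL_{\mu+1})\le\frac14$, which completes the induction.

For $\mu=d-1$ we have $\cR_\mu=\cH$, so~\eqref{eq:ind2} and~\eqref{eq:ind3} read $\|\xi\|^2\le d^2Jg$ and $\cE(u)\le\frac12$. Finally, $A^2\ge A$ by~\ref{A1}, and thus
\[
 \|\xi\|^2=\langle u,A^2u\rangle-\cE(u)^2\ge\cE(u)(1-\cE(u))\ge\tfrac12\cE(u).\qedhere
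\]
\end{proof}

\begin{theorem}\label{thm:convergence}
Let Assumptions~\ref{A0}--\ref{A3} hold, let $\delta\in(0,1]$, and let
\begin{equation}\label{eq:Dbound}
 D\ge4nr_0d^2\Bigl(\frac{32d^3J^2}{\gamma\delta}\Bigr)^{1/\alpha}.
\end{equation}
Then for every initial value, all iterates of Algorithm~\ref{alg:dmrg} after the first $C(d^3+d^2\log(1/\delta))$ half sweeps satisfy $\cE(u)\le\delta$. The constant $C$ depends only on $J$ and $\gamma$.
\end{theorem}

\begin{proof}
Stage $j$ consists of the half sweeps with $\eta=2^{-j}$. Every replacement in this stage lowers $\cE(u)\in[0,dJ]$ by more than $2^{-j}$. Hence the stage is finite, and it ends at a $2^{-j}$-stationary vector. Let $j_0\le j_1$ be the smallest indices with
\[
 2^{-j_0}\le\frac{\gamma}{4d^2J},\qquad 2^{-j_1}\le\frac{\gamma\delta}{4d^2J}.
\]
By~\eqref{eq:Dbound} we have $\theta_D\le\gamma\delta/(8d^2J)<2^{-j_1}$. For $j_0\le j\le j_1$, Theorem~\ref{thm:stationary} therefore shows that $\cE(u)\le4d^2J2^{-j}$ at the end of stage $j$. For $j=j_1$ this is at most $\delta$, and the energy never increases afterwards.

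The stages $0,\dots,j_0$ together contain at most $dJ2^{j_0}\le8d^3J^2/\gamma$ replacements. Each of the following $j_1-j_0\le1+\log_2(1/\delta)$ stages contains at most $8d^2J$ replacements, by the bound at the end of the preceding stage. Up to the end of stage $j_1$, exactly $j_1+1$ half sweeps contain no replacement. Adding these numbers proves the claim.
\end{proof}

\begin{remark}\label{rem:inexact}
The local problems need not be solved exactly. Suppose that the unit vector $w\in\cS_\mu$ only satisfies $\cE(w)\le e(\cS_\mu)+\vartheta$, and let $G=A_{\cS_\mu}-e(\cS_\mu)$. Then $\|Gw\|\le\sqrt{dJ\vartheta}$. In the proof of Proposition~\ref{prop:truncation} we now have $Kw_1=f+P_{\cX\otimes\cY}Gw$, which adds $\sqrt{dJ\vartheta}/\gamma$ to the bound for $\tau_D(w)$. Moreover, $\|G^{1/2}\tilde w\|\le\sqrt\vartheta+\sqrt{2dJ}\,\tau_D(w)$. With $\vartheta\le\eta/d^2$, both theorems thus remain valid with modified constants.
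\end{remark}

\section{Properties of gapped ground states}\label{sec:groundstates}

We return to the chain~\eqref{eq:model} with a simple lowest eigenvalue and gap at least $1$, and use the notation of Section~\ref{sec:abstract} for its $N$ sites. In this section, positive constants $C$ and $c$ depend only on $q$ and $J_0$. For a set $I$ of sites, $\rho_I(x)$ denotes the reduced density matrix of a unit vector $x$, defined by $\tr(\rho_I(x)O)=\langle x,Ox\rangle$ for all operators $O$ on $\cH_I$. The trace norm is denoted by $\|\cdot\|_1$.

\subsection{Area law and decoupling}

We use two known results. The first is the area law~\cite{Hastings07,AKLV13}. The second is exponential clustering~\cite{HK06}, in the version of~\cite{NS09} whose constant depends only on the boundaries of the supports.

\begin{theorem}\label{thm:known}
The ground state of~\eqref{eq:model} has the following properties.
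\begin{enumerate}[label={\upshape(\roman*)},itemsep=3pt]
\item At every bond, its singular values satisfy $-\sum_j\sigma_j^2\log\sigma_j^2\le C$.
\item If $X$ acts on the sites $\le a$ and $Y$ acts on the sites $\ge b$, where $a<b$, then
\[
 |\langle\Omega,XY\Omega\rangle-\langle\Omega,X\Omega\rangle\langle\Omega,Y\Omega\rangle|\le Ce^{-c(b-a)}\|X\|\|Y\|.
\]
\end{enumerate}
\end{theorem}

Consequences of the following kind are also known; compare~\cite{BH15,DB19}. A proof is included in the appendix.

\begin{lemma}\label{lem:decoupling}
At every bond, $\tau_r(\Omega)\le Cr^{-c}$ for all $r\in\N$. Furthermore, for $1\le a<b\le N$,
\[
 \bigl\|\rho_{[1,a]\cup[b,N]}(\Omega)-\rho_{[1,a]}(\Omega)\otimes\rho_{[b,N]}(\Omega)\bigr\|_1\le Ce^{-c(b-a)}.
\]
\end{lemma}

\subsection{An approximate symmetry of two copies}

Interchanging the right halves of two copies of $\Omega$ costs energy at the cut. We now show that a local unitary operator repairs this. The construction is a finite-volume counterpart of the local implementation of the flip automorphism by D'Antoni and Longo~\cite{DL83}. Uhlmann's theorem is applied to states with decaying correlations in a similar way in~\cite{BH15}.

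\begin{proposition}\label{prop:swap}
There are $k\ge3$ and $\varepsilon>0$, depending only on $q$ and $J_0$, with the following property. For every interval $I=[a,b]\subseteq[1,N]$ of $k$ sites, there is a unitary operator $W$ on the two copies of $\cH_{[a+1,b-1]}$ such that $T=WF_{>b-1}$ satisfies
\[
 \|(\bA T-T\bA)(x\otimes y)\|\le\tfrac18
\]
for all unit vectors $x,y$ with $\|\rho_I(x)-\rho_I(\Omega)\|_1\le\varepsilon$ and $\|\rho_I(y)-\rho_I(\Omega)\|_1\le\varepsilon$.
\end{proposition}

\begin{proof}
Let $k\ge3$ be arbitrary for the moment, and let $\Phi=\Omega\otimes\Omega$. Denote by $\rho$ and $\rho'$ the reduced density matrices of $\Phi$ and $F_{>b-1}\Phi$ on the two copies of $[1,a]\cup[b,N]$. By Lemma~\ref{lem:decoupling}, $\rho$ is within $Ce^{-ck}$ of $(\rho_{[1,a]}(\Omega)\otimes\rho_{[b,N]}(\Omega))^{\otimes2}$ in trace norm. The latter matrix commutes with $F_{>b-1}$, so $\|\rho-\rho'\|_1\le2Ce^{-ck}$.

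By Uhlmann's theorem and the Fuchs--van de Graaf inequality~\cite[Section~3.2]{Watrous18}, two purifications of $\rho$ and $\rho'$ can be brought to a real overlap of at least $1-\frac12\|\rho-\rho'\|_1$ by a unitary operator on the purifying factor. Here this factor consists of the two copies of $\cH_{[a+1,b-1]}$. We thus obtain $W$ such that, with new constants,
\[
 \zeta=T\Phi-\Phi\qquad\text{satisfies}\qquad\|\zeta\|\le Ce^{-ck}.
\]

Consider the Hermitian operator $Z=T^*\bA T-\bA$. For $j<a$ and for $j\ge b$, the term $\mathbf h_j=h_j\otimes\id+\id\otimes h_j$ commutes with both $W$ and $F_{>b-1}$. Hence
\[
 Z=T^*\mathbf H_IT-\mathbf H_I,\qquad \mathbf H_I=\sum_{j=a}^{b-1}\mathbf h_j.
\]
The interchange of the sites $>b$ cancels in this expression, so $Z$ acts only on the two copies of $I$. Let $\Lambda=2(k+1)J_0$. Then $\|Z\|\le\Lambda$, because $0\le\mathbf H_I\le\Lambda$. At most $k+1$ terms $\mathbf h_j$ fail to commute with $Z$, and so $\|\bA Z-Z\bA\|\le2\Lambda^2$.

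From $\bA\Phi=0$ and $\bA T=T(\bA+Z)$ we get $TZ\Phi=\bA\zeta$. Therefore
\[
 \|Z\Phi\|^2=\langle\zeta,\bA TZ\Phi\rangle=\bigl\langle\zeta,T(\bA Z-Z\bA+Z^2)\Phi\bigr\rangle\le3\Lambda^2\|\zeta\|.
\]
For $x$ and $y$ as in the statement, it follows that
\begin{align*}
 \|(\bA T-T\bA)(x\otimes y)\|^2&=\tr\bigl(Z^2(\rho_I(x)\otimes\rho_I(y))\bigr)\\
 &\le\|Z\Phi\|^2+2\varepsilon\Lambda^2\le\Lambda^2(3Ce^{-ck}+2\varepsilon).
\end{align*}
Since $\Lambda$ grows only linearly in $k$, we can choose first $k$ and then $\varepsilon$ so that the right side is at most $\frac1{64}$.
\end{proof}

\section{Application to the model problem}\label{sec:application}

We consider a family of chains~\eqref{eq:model} of varying length $N$, subject to the following conditions. For $I=[a,b]$ and $R\in\N$ we write $I^R=[a-R,b+R]$.

\begin{enumerate}[label=\textbf{B\arabic*},itemsep=4pt]
\item\label{B1} (Uniform gap) The constants $q$ and $J_0$ are the same for all chains in the family. Each chain has a simple lowest eigenvalue and a gap of at least $1$.
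\item\label{B2} (No false vacuum) For all $k\in\N$ and $\varepsilon>0$ there are $R\in\N$ and $\gamma>0$ such that the following holds for every chain in the family. If $I$ is an interval of $k$ sites with $I^R\subseteq[1,N]$ and $x$ is $\gamma$-minimal on $I^R$, then $\|\rho_I(x)-\rho_I(\Omega)\|_1\le\varepsilon$.
\end{enumerate}

For $N\ge2\ell$, \emph{grouping by $\ell$} means that we divide the chain into $d=\lfloor N/\ell\rfloor$ consecutive blocks of $\ell$ sites, add the remaining sites to the last block, and let $\cH_\mu$ be the space of the $\mu$-th block.

\subsection{Discussion of the assumptions}

Assume~\ref{B1}. Every $h_j$ acts within two adjacent blocks, so~\ref{A0} holds with $n=q^{2\ell}$ and $J=3\ell J_0$. Assumption~\ref{A1} is unaffected by grouping, and~\ref{A2} follows from Lemma~\ref{lem:decoupling} with $r_0$ depending only on $q$ and $J_0$. It remains to verify~\ref{A3}.

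\subsubsection{Chains without false vacua}

\begin{proposition}\label{prop:grouping}
Assume~\ref{B1} and~\ref{B2}. There are $\ell_0\in\N$ and $\gamma>0$ such that after grouping by any $\ell\ge\ell_0$, all chains in the family with $N\ge2\ell$ satisfy~\ref{A3}.
\end{proposition}

\begin{proof}
Take $k$ and $\varepsilon$ from Proposition~\ref{prop:swap}, and then $R$ and $\gamma$ from~\ref{B2}. We may assume $\gamma\le\frac1{64}$. With $\ell_0=k+2R$, the $\mu$-th block contains $I^R$ for some interval $I=[a,b]$ of $k$ sites. The associated operator $T$ has the form required in~\ref{A3}, where $W_\mu$ is the product of $W$ and the interchange of the sites $\ge b$ within this block. Vectors that are $\gamma$-minimal on the block are $\gamma$-minimal on $I^R$. By~\ref{B2}, Proposition~\ref{prop:swap} applies to them.
\end{proof}

\subsubsection{Translation invariant chains}

Call the family \emph{translation invariant} if $h_2,\dots,h_{N-2}$ are translates of a single operator $h$ that does not depend on $N$. The boundary terms $h_1$ and $h_{N-1}$ may differ from $h$. On the infinite chain $\mathbb Z$ with interaction $h$, the commutator $[H,O]=\sum_j[h_j,O]$ is a finite sum for every local operator $O$. A state $\omega$, that is, a positive normalized functional on the local operators, is a \emph{ground state in infinite volume} if
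\[
 \omega(O^*[H,O])\ge0\qquad\text{for all local }O.
\]
The next proof rests on the relation between this notion and local energy minimization, which goes back to~\cite{BKR78}.

\begin{proposition}\label{prop:TI}
A translation invariant family with a unique ground state $\omega$ in infinite volume satisfies~\ref{B2}.
\end{proposition}

\begin{proof}
Let $x\in\cS$ be $\gamma$-minimal on some interval, and let finitely many operators $O_i$ on this interval satisfy $\sum_iO_i^*O_i=\id$. Since $O_ix\in\cS$,
\begin{equation}\label{eq:kraus}
 \sum_i\langle x,O_i^*[H,O_i]x\rangle=\sum_i\langle O_ix,AO_ix\rangle-\cE(x)\ge e(\cS)-\cE(x)\ge-\gamma.
\end{equation}

Fix $k$ and $\varepsilon$, and let $\omega_k$ be the density matrix of $\omega$ on $[1,k]$. We claim that for large $R$ and $\gamma=1/R$, every $x$ as in~\ref{B2} satisfies $\|\rho_I(x)-\omega_k\|_1\le\varepsilon/2$. Since $\Omega$ is $0$-minimal on every interval, this implies~\ref{B2}.

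If the claim fails, there are counterexamples $x_R$ for a sequence $R\to\infty$. Translate the chains so that $I=[1,k]$; then both ends recede to infinity. Along a diagonal subsequence, $\langle x_R,Ox_R\rangle$ converges for every local $O$. The limit is a state $\omega'\ne\omega$, and by~\eqref{eq:kraus},
\[
 \sum_i\omega'(O_i^*[H,O_i])\ge0\qquad\text{for all local $O_i$ with }\sum_iO_i^*O_i=\id.
\]
First take the single operator $e^{\mathrm itG}$ with a local Hermitian $G$. Letting $t\to0$ from both sides shows that $\omega'([H,G])=0$. Next take $O_1=\sqrt t\,O$ and $O_2=(\id-tO^*O)^{1/2}$. Dividing by $t$ and letting $t\searrow0$ gives
\[
 \omega'(O^*[H,O])\ge\tfrac12\omega'([H,O^*O])=0.
\]
Thus $\omega'$ is a second ground state, a contradiction.
\end{proof}

\subsubsection{Weakly coupled chains}

Call the family \emph{weakly coupled} if every chain can be written as $H=\sum_ja_j+\sum_jv_j$, where $a_j$ acts on site $j$, $v_j$ acts on the sites $j$ and $j+1$, and $\|v_j\|\le\frac1{32}$. In this case~\ref{A3} holds without grouping, with $W_\mu=\id$ and $\gamma=\frac1{64}$. Indeed, $F_{>\mu}$ commutes with all doubled terms except $v_\mu\otimes\id+\id\otimes v_\mu$, and so
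\[
 \|\bA F_{>\mu}-F_{>\mu}\bA\|\le4\|v_\mu\|\le\tfrac18.
\]

\subsection{Main results}

In both theorems, we consider a family satisfying~\ref{B1} and one of the following:
\begin{enumerate}[label=(\alph*)]
\item it has no false vacuum in the sense of~\ref{B2};
\item it is translation invariant and has a unique ground state in infinite volume;
\item it is weakly coupled.
\end{enumerate}
We group by a fixed $\ell\ge\ell_0$ in the cases (a) and (b), take $\ell=1$ in the case (c), and let $N\ge2\ell$. By the preceding discussion, \ref{A0}--\ref{A3} then hold with $n$, $J$, $r_0$ and $\gamma$ independent of $N$. The results now follow from Theorems~\ref{thm:stationary} and~\ref{thm:convergence}, together with $d\le N$ and $A\ge\id-P_\Omega$.

\begin{theorem}[Absence of spurious fixed points]\label{thm:mainfixed}
There are constants $C$ and $p$, depending only on the family and on $\ell$, such that the following holds for all $\delta\in(0,1]$ and $D\ge C(N/\delta)^p$. Every $\eta$-stationary vector $u$ with $\eta\le\delta/(CN^2)$ satisfies
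\begin{equation}\label{eq:final}
 1-|\langle u,\Omega\rangle|^2\le\langle u,Hu\rangle-\lambda_0\le\delta.
\end{equation}
In particular, this holds for every fixed point of the classical two-site DMRG method.
\end{theorem}

\begin{theorem}[Convergence from arbitrary initial values]\label{thm:mainconv}
There are constants $C$ and $p$, depending only on the family and on $\ell$, such that the following holds for all $\delta\in(0,1]$ and $D\ge C(N/\delta)^p$. For every initial unit vector with ranks at most $D$, all iterates of Algorithm~\ref{alg:dmrg} after the first $C(N^3+N^2\log(1/\delta))$ half sweeps satisfy~\eqref{eq:final}.
\end{theorem}

A half sweep requires $O(N)$ Hermitian eigenvalue problems of size at most $n^2D^2$ and $O(N)$ SVDs of size at most $nD$. For $D=\lceil C(N/\delta)^p\rceil$, the total cost is therefore polynomial in $N$ and $1/\delta$; see also Remark~\ref{rem:inexact}. In the case (b), the constants come from a compactness argument and are not explicit.

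\begin{remark}
The case (b) covers the entire paramagnetic phase $g>1$ of the transverse field Ising chain $H=-\sum_j\sigma^x_j\sigma^x_{j+1}-g\sum_j\sigma^z_j$, after shifting and scaling. Uniqueness in infinite volume is proved in~\cite{AM85}. By the Jordan--Wigner transformation, the gap of the open chain is twice the smallest singular value of a bidiagonal matrix with diagonal entries $g$ and off-diagonal entries $1$, and hence at least $2(g-1)$. For $g\ge17$ the case (c) applies, and no grouping is needed.
\end{remark}

\begin{remark}\label{rem:necessity}
Neither the exclusion of false vacua nor the grouping can be omitted. Let $d\ge3$, and start from the basis vector $(1,\dots,1)$. Every other basis vector in $\cS_\mu$ has $s_j\ne s_{j+1}$ for some $j$. For the family~\eqref{eq:falsevac}, which is translation invariant and satisfies~\ref{B1}, the initial vector is thus the only minimizer in each $\cS_\mu$ up to a phase, for all $\ell$ and $D$. The same is true for
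\[
 H(s)=\sum_{j=1}^Ns_j+m\sum_{j=1}^{N-1}|s_j-s_{j+1}|,\qquad m\in\N,
\]
as long as $3\ell\le m$. This second family does satisfy~\ref{B2}, with $R=2m+1$. To see this, let $s$ be a configuration on $I^R$ that does not vanish on $I$. If it has zeros on both sides of $I$, set all entries between two such zeros to zero. Otherwise it has at least $R$ ones, and we set all its entries to zero. In either case the energy drops by at least $1$. Applying~\eqref{eq:kraus} to the rank-one operators that make these changes, and that keep the other configurations, shows that a $\gamma$-minimal vector has weight at most $\gamma$ on configurations not vanishing on $I$.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem:decoupling}}

Fix a bond, and let $\chi=a_1\otimes b_1$ be the product of the leading singular vectors of $\Omega$, so that $\langle\Omega,\chi\rangle=\sigma_1$. The entropy in Theorem~\ref{thm:known}(i) is at least $-\log\sigma_1^2$, and hence $\sigma_1\ge c$. By the gap condition, $\|e^{-tA}\chi-\sigma_1\Omega\|\le e^{-t}$. Lemma~\ref{lem:flow}, applied to the full space, gives $\|e^{-tA}\chi\|_*\le e^{\kappa_0t}$ with $\kappa_0=(q^2+1)J_0$. By~\eqref{eq:stechkin},
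\[
 \sigma_1\tau_r(\Omega)\le e^{-t}+r^{-1/2}e^{\kappa_0t}.
\]
Choosing $t$ with $e^{(\kappa_0+1)t}=r^{1/2}$ yields $\tau_r(\Omega)\le2\sigma_1^{-1}r^{-1/(2\kappa_0+2)}$, which is the first assertion.

For the second, let $\rho=\rho_{[1,a]\cup[b,N]}(\Omega)$ and $\hat\rho=\rho_{[1,a]}(\Omega)\otimes\rho_{[b,N]}(\Omega)$. Let $\Pi=\Pi_{\mathrm L}\otimes\Pi_{\mathrm R}$, where $\Pi_{\mathrm L}$ projects onto the first $r$ left singular vectors of $\Omega$ at bond $a$, and $\Pi_{\mathrm R}$ onto the first $r$ right singular vectors at bond $b-1$. Denote by $t_r$ the maximum of $\tau_r(\Omega)$ over all bonds. Since $\id-\Pi\le(\id-\Pi_{\mathrm L})+(\id-\Pi_{\mathrm R})$, we have $\tr((\id-\Pi)\rho)\le2t_r^2$. The Cauchy--Schwarz inequality for the Hilbert--Schmidt norm gives
\[
 \|\rho-\Pi\rho\Pi\|_1\le\|(\id-\Pi)\rho\|_1+\|\Pi\rho(\id-\Pi)\|_1\le2\sqrt{\tr((\id-\Pi)\rho)}\le3t_r,
\]
and the same bound holds for $\hat\rho$. In the product basis of singular vectors, $\Pi(\rho-\hat\rho)\Pi$ has at most $r^4$ entries. Each is a correlation as in Theorem~\ref{thm:known}(ii), with operators $X$ and $Y$ of rank one and norm one. Hence, with the constants of that theorem,
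\[
 \|\rho-\hat\rho\|_1\le6t_r+Cr^4e^{-c(b-a)}.
\]
For $r=\lceil e^{c(b-a)/8}\rceil$, both terms decay exponentially in $b-a$. \qed

\end{document}
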